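\documentclass{article}

\usepackage{amsmath}
\usepackage{amsthm}
\usepackage{amssymb}

\title{Holomorphic Diffeomorphisms of Stein Manifolds\\ with Semisimple Symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\noi}{\noindent}
\newcommand{\pf}{{\noi \it Proof: }}
\newcommand{\rmk}{\noi {\sc Remark: }}
\newcommand{\cd}{{\mathcal D}}
\newcommand{\ce}{{\mathcal E}}
\newcommand{\cl}{{\mathcal L}}
\newcommand{\co}{{\mathcal O}}
\newcommand{\cx}{{\mathcal X}}
\newcommand{\fg}{{\mathfrak g}}
\newcommand{\fj}{{\mathfrak j}}
\newcommand{\fk}{{\mathfrak k}}
\newcommand{\fq}{{\mathfrak q}}
\newcommand{\fr}{{\mathfrak r}}
\newcommand{\fs}{{\mathfrak s}}
\newcommand{\ft}{{\mathfrak t}}
\newcommand{\fu}{{\mathfrak u}}
\newcommand{\fz}{{\mathfrak z}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\vp}{\varphi}
\newcommand{\di}{\partial}
\newcommand{\diff}{{\rm Diff}_{\co}}
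\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\Lie}{\operatorname{Lie}}

\newtheorem{thm}{\sc Theorem}[section]
\newtheorem{lem}[thm]{\sc Lemma}
\newtheorem{prop}[thm]{\sc Proposition}
\newtheorem{cor}[thm]{\sc Corollary}
\newtheorem{defn}[thm]{\sc Definition}
\newtheorem{qn}[thm]{\sc Question}

\begin{document}
\maketitle

\section{Introduction}

Anders\'en and Lempert \cite{al} discovered that on $\C^n$, $n\ge 2$,
every holomorphic vector field is a limit of sums of complete ones.
Varolin \cite{v1} isolated the feature responsible for the many
applications of this fact. A complex manifold $X$ has the {\it density
property} if its complete holomorphic vector fields generate a dense
subalgebra of the Lie algebra of all holomorphic vector fields. A
smooth affine variety has the {\it algebraic density property} if its
complete algebraic vector fields generate all algebraic vector fields.
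The second property implies the first.

T\'oth and Varolin \cite{tv} proved the density property for $G/K$,
where $G$ is a complex semisimple group of adjoint type and $K$ is
reductive. Their theorem was extended by Donzelli, Dvorsky and Kaliman
\cite{ddk}, and then by Kaliman and Kutzschebauch \cite{kk3}, who
obtained the algebraic density property for all connected affine
homogeneous spaces of linear algebraic groups other than $\C$ and
$(\C^*)^n$. For actions that are not transitive, the closest work is
that of Andrist, Draisma, Freudenburg, Huang and Kutzschebauch
\cite{adfhk}. They treat algebraic actions of $SL_2(\C)$ on affine
varieties $X$, and show that the standard basis of the Lie algebra is
a compatible triple, to which the known criteria can be applied,
exactly when the adjoint representation occurs in $\C[X]$.

In this paper we show that any nontrivial action of a semisimple group
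will do. It need not be transitive or algebraic, and no condition on
weights or isotropy groups is required. The density property then
becomes equivalent to one of its most elementary consequences for the
group $\diff(X)$ of holomorphic diffeomorphisms. All manifolds below
are connected.

\begin{thm}\label{main}
Let $X$ be a Stein manifold on which a connected complex semisimple
Lie group acts holomorphically and nontrivially. The following are
equivalent.
\begin{enumerate}
\item $X$ has the density property.
\item $\diff(X)$ acts doubly transitively on $X$.
\item $\diff(X)$ acts transitively on $X$ and preserves no holomorphic
foliation of rank $r$ with $0<r<\dim X$.
\end{enumerate}
\end{thm}

\noi Transitivity alone is not enough, as the product of $SL_2(\C)$
and a disk shows.

For homogeneous spaces we can rule out the invariant foliation, and
thereby pass from linear algebraic groups to arbitrary complex Lie
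groups.

\begin{thm}\label{homog}
Let $G$ be a connected complex Lie group with Lie algebra $\fg$, and
$K$ a closed complex subgroup such that $X=G/K$ is Stein of dimension
$n\ge 2$. Then $X$ has the density property in each of the following
cases.
\begin{enumerate}
\item[a)] $\fg=[\fg,\fg]$.
\item[b)] $K$ has finitely many components, and $X$ is not
biholomorphic to $(\C^*)^n$.
\end{enumerate}
\end{thm}

\noi In particular, every simply connected Stein manifold of dimension
at least two that is homogeneous under a complex Lie group has the
density property.

The method also works in the algebraic category. A smooth affine
variety is {\it flexible} if its locally nilpotent vector fields span
every tangent space \cite{afkkz}.

\begin{thm}\label{flex}
Let $X$ be a smooth flexible affine variety of dimension $n\ge2$. Then
$X$ has the algebraic density property in each of the following cases.
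\begin{enumerate}
\item[a)] A connected reductive group of dimension at least two acts
algebraically and effectively on $X$.
\item[b)] $n=2$.
\end{enumerate}
\end{thm}

\noi Part a) covers every nontrivial algebraic action of $SL_2(\C)$.
Part b) yields the following statement, conjectured by Andrist
\cite{an}. Special classes of these surfaces were treated in
\cite{kk2,do,akp,an}.

\begin{cor}\label{giz}
Every Gizatullin surface on which the group of algebraic automorphisms
acts transitively has the algebraic density property.
\end{cor}

T\'oth and Varolin also asked whether the density property passes to
finite covers. In the presence of semisimple symmetry it passes to all
covers.

\begin{thm}\label{lift}
If $X$ is as in Theorem \ref{main} and has the density property, then
so does every connected unramified covering space of $X$.
\end{thm}

As in the work of Kaliman and Kutzschebauch \cite{kk1}, we look for a
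module over the ring of functions inside the Lie algebra generated by
the complete fields, and move it around by automorphisms. In
\cite{kk1} the module comes from a compatible pair of fields, and in
\cite{afhks} from a compatible tuple. Both notions require a function
that is a first integral of one field and has degree exactly one with
respect to another. Our new ingredient is a double commutator identity
(Lemma \ref{identity}) that removes this requirement. The idea of
using iterated brackets to manufacture multiplication by functions is
familiar from proofs of simplicity of Lie algebras of vector fields;
see \cite{bf}. The resulting criterion (Corollary \ref{criterion})
makes no mention of a Lie group, and is necessary as well as
sufficient.

\medskip

We add two remarks on the limits of these results.

\noi {\bf 1.} We do not decide whether $(\C^*)^n$, $n\ge2$, has the
density property, nor do we treat all subgroups $K$ with infinitely
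many components. We do prove the density property for the quotient of
the complex Heisenberg group by its integer points. Like the torus,
this manifold has the homotopy type of a compact aspherical manifold
of half its real dimension.

\noi {\bf 2.} We do not prove that every smooth flexible variety has
the algebraic density property. By Proposition \ref{integral}, this
would follow from a positive answer to the next question.

\begin{qn}
Does every smooth flexible affine variety of dimension at least three
admit a finite morphism to some $\C^N$, each of whose components is a
first integral of a nonzero complete algebraic vector field?
\end{qn}

\noi Section \ref{background} fixes notation and collects standard
facts. Section \ref{reduce} contains the criterion. In Section
\ref{examples} we apply it to flexible varieties, proving Theorem
\ref{flex} and Corollary \ref{giz}, and to the Heisenberg quotient.
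Theorems \ref{main} and \ref{homog} are proved in Section
\ref{proofs}, and Theorem \ref{lift} in Section \ref{lifting}.

\section{Background Material}\label{background}

\subsection*{Holomorphic vector fields}

Complete means complete in complex time. We work in two settings at
once, always with $n=\dim X$.

In the {\it holomorphic setting}, $X$ is a Stein manifold,
$A=\co(X)$, $\cx$ is the module of holomorphic vector fields,
$\Gamma=\diff(X)$, and $\cl$ is the closure of the Lie algebra
generated by the complete fields in $\cx$.

In the {\it algebraic setting}, $X$ is a smooth irreducible affine
variety, $A=\C[X]$, $\cx$ is the module of algebraic vector fields,
$\Gamma$ is the group of algebraic automorphisms, and $\cl$ is the Lie
algebra generated by the complete fields in $\cx$. In this setting a
{\it dense} linear subspace means the whole space.

In both cases $A$ is an integral domain, $\cl$ is $\Gamma$-invariant,
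and the goal is to prove $\cl=\cx$. Subalgebras of $A$ are assumed to
contain the constants.

\begin{lem}\label{approx}\
\begin{enumerate}
\item[a)] Let $N$ be an $A$-module of sections of a vector bundle on
$X$ whose values span every fiber. Then $N$ is dense in the module of
all sections.
\item[b)] In the holomorphic setting, let $A_1\subset A_2\subset\cdots$
be subalgebras of $A$ with dense union, and let $Z\subset X$ be
compact. There is a $k$ such that every element of $A$ is a uniform
limit on $Z$ of elements of $A_k$.
\end{enumerate}
\end{lem}

\pf a) The algebraic case is Nakayama's Lemma. In the holomorphic
case, finitely many elements of $N$ span the bundle over a Stein
neighborhood of a given $\co(X)$-convex compact set. By Cartan's
Theorem B, every section is a combination of them there. Approximate
the coefficients by the Oka--Weil Theorem.

b) Embed $X$ properly in some $\C^N$, and choose an open ball $B_r$
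about the origin containing $Z$. For large $k$ there is a map $\Phi$
with components in $A_k$ so close to the inclusion on
$X\cap\overline B_{r+2}$ that $\Phi(Z)\subset B_r$, and that on
$X\cap\overline B_{r+1}$ the map $\Phi$ is an injective immersion with
$|\Phi(x)-x|<1$. Then $\Phi$ maps
$X\cap B_{r+1}\cap\Phi^{-1}(B_r)$ biholomorphically onto a closed
submanifold of $B_r$. For $u\in A$, the function $u\circ\Phi^{-1}$
extends from this submanifold to $B_r$. Hence $u$ is a uniform limit
on $Z$ of polynomials in $\Phi$. \qed

\subsection*{General shears}

For $\xi\in\cx$ put $I^j(\xi)=\{f\in A\ ;\ \xi^jf=0\}$. The elements
of the algebra $I^1(\xi)$ are the {\it first integrals} of $\xi$, and
$I^2(\xi)$ is a module over $I^1(\xi)$.

\begin{prop}[Varolin \cite{v3}]\label{shear}
If $\xi$ is complete and $f\in I^2(\xi)$, then $f\xi$ is complete.
\end{prop}

\noi The fields $f\xi$ are called {\it overshears} of $\xi$.

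\begin{defn}
A nonzero complete field $\xi$ is {\em fibered} if it has $n-1$ first
integrals whose differentials are independent at some point. It is of
{\em unipotent type} if, in addition, $I^2(\xi)\ne I^1(\xi)$. We write
$A_{\rm int}$ for the subalgebra of $A$ generated by the first
integrals of all nonzero complete fields.
\end{defn}

Two fields are {\it parallel} if their exterior product vanishes
identically. If $\xi$ is fibered, then a field annihilates $I^1(\xi)$
if and only if it is parallel to $\xi$. The next lemma is the usual
local slice argument.

\begin{lem}\label{lnd}
Let $\theta\neq0$ be a complete field that preserves a dense
subalgebra $A'\subset A$ and is locally nilpotent on it. Then $\theta$
is of unipotent type.
\end{lem}

\pf There is an $s\in A'$ with $a=\theta s\ne0$ and $\theta a=0$. If
$g\in A'$ and $\theta^{d+1}g=0$, then $\theta^d$ annihilates
$a^dg-(\theta^dg)s^d/d!$. By induction on $d$, we have
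$a^kg\in I^1(\theta)[s]$ for some $k$. So at a point where $a\ne0$ the
cotangent space is spanned by $ds$ and the differentials of first
integrals. \qed

\subsection*{Semisimple Lie algebras}

When a complex Lie group acts on $X$, we identify an element $Y$ of
its Lie algebra with the complete field given by
$Yf(x)=\frac{d}{dt}\big|_{t=0}f(e^{-tY}x)$. This preserves brackets.
Let $E,F,H$ be the basis of $\mathfrak{sl}_2(\C)$ with $[H,E]=2E$,
$[H,F]=-2F$ and $[E,F]=H$.

\begin{lem}\label{sl2}
Suppose $SL_2(\C)$ acts nontrivially on $X$, holomorphically or
algebraically according to the setting. Then $E$ and $F$ are
nonparallel fields of unipotent type, and $A_{\rm int}$ is dense in
$A$.
\end{lem}

\pf Let $A'$ be the algebra of functions that lie in finite
dimensional invariant subspaces. In the algebraic setting $A'=A$. In
the holomorphic setting $A'$ is dense by the Peter--Weyl Theorem for
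$SU(2)$, since a finite dimensional $SU(2)$-invariant subspace of $A$
is $SL_2(\C)$-invariant. The fields $E$ and $F$ are nonzero because
$\mathfrak{sl}_2(\C)$ is simple, and Lemma \ref{lnd} applies to both.
A highest weight vector $f\in A'$ of positive weight has $Ef=0\ne Ff$,
so they are not parallel. Finally, each irreducible summand of $A'$ is
spanned by the translates of its highest weight vector, and these are
first integrals of conjugates of $E$. \qed

\medskip

A semisimple Lie algebra is spanned by subalgebras isomorphic to
$\mathfrak{sl}_2(\C)$. Hence a nontrivial action of a connected
semisimple group yields a nontrivial action of $SL_2(\C)$.

\subsection*{Homogeneous spaces}

We use the following classical facts; see \cite{ho}. A Lie group $K$
with finitely many components has a maximal compact subgroup $U_0$,
and $K=U_0K^0$. If $G$ is connected, its maximal compact subgroups $U$
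are conjugate, every compact subgroup lies in one, and $U\to G$ is a
homotopy equivalence. In particular the preimage of $U$ in the
universal cover of $G$ is connected. A connected normal Lie subgroup
of a simply connected Lie group is closed and simply connected, and
the quotient is simply connected.

Let $R$ be a simply connected solvable complex Lie group. By Lie's
Theorem, any chain of ideals of its Lie algebra $\fr$ refines to a
chain of ideals $\fr=\fr_0\supset\dots\supset\fr_d=0$ with one
dimensional quotients. Call a basis {\it adapted} if
$Y_i\in\fr_{i-1}\setminus\fr_i$ for some such chain.

\begin{lem}\label{coords}
For an adapted basis, the product of the factors $\exp(t_iY_i)$, taken
in any fixed order, defines a biholomorphism $\C^d\to R$. Every
connected complex Lie subgroup $J\subset R$ is closed and simply
connected. If the adapted basis contains a basis of $\Lie J$, placed
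last, and $\sigma(z)$, $z\in\C^m$, is the product of the other
factors, then $(z,j)\mapsto\sigma(z)j$ is a biholomorphism
$\C^m\times J\to R$.
\end{lem}

\pf The subgroup $\exp(\C Y_d)\cong\C$ is closed and normal. Moving
the factor $\exp(t_dY_d)$ to the far right multiplies $t_d$ by a
nowhere zero holomorphic function of the other variables. So the first
assertion follows by induction from the quotient by this subgroup.
Given $J$ and the chain, one obtains an adapted basis containing a
basis of $\Lie J$ by taking $Y_i\in\Lie J$ whenever possible. The
first assertion, applied to the universal cover of $J$, shows that $J$
is the product of the corresponding one parameter groups. The rest
follows. \qed

\section{Reduction to first integrals}\label{reduce}

\subsection*{A double commutator}

\begin{lem}\label{identity}
Let $\theta,\eta\in\cx$ and $f,s\in A$, with $\theta f=0$. Then
$$
[s\theta,[f\theta,\eta]]-[fs\theta,[\theta,\eta]]
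=(\theta s)(\eta f)\,\theta .
$$
In particular, if $\theta$ is complete, $s\in I^2(\theta)$ and
$\eta\in\cl$, then $(\theta s)(\eta f)\theta\in\cl$.
\end{lem}

\pf Put $\zeta=[\theta,\eta]$. Then $\zeta f=\theta\eta f$ and
$[f\theta,\eta]=f\zeta-(\eta f)\theta$. Therefore
\begin{align*}
[s\theta,[f\theta,\eta]]&=f[s\theta,\zeta]-s(\theta\eta f)\theta
+(\eta f)(\theta s)\theta,\\
[fs\theta,\zeta]&=f[s\theta,\zeta]-s(\theta\eta f)\theta,
\end{align*}
and we subtract. For the last statement, $f\theta$, $s\theta$ and
$fs\theta$ are complete by Proposition \ref{shear}. \qed

\medskip

The right side of the identity is $A$-linear in $\eta$, and nothing is
assumed about how $\eta$ is related to $\theta$. This lets us multiply
first integrals of unrelated fields.

\begin{prop}\label{multiplier}
Let $\theta$ and $\delta$ be nonparallel fields of unipotent type. Let
$\xi_1,\dots,\xi_k$ be any nonzero complete fields, and let $B$ be the
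algebra generated by $I^1(\xi_1),\dots,I^1(\xi_k)$. Then there is a
nonzero $h\in A$ with $hB\,\theta\subset\cl$.
\end{prop}

\pf Set
$$
V=\{u\in A\ ;\ u\theta\in\cl\},\qquad M=\{m\in A\ ;\ mV\subset V\}.
$$
Then $M$ is a subalgebra of $A$, and $M\subset V$ because $1\in V$.
The algebra $B$ is spanned by the products $c_1\cdots c_k$ with
$c_i\in I^1(\xi_i)$. So it suffices to find, for each nonzero complete
field $\xi$, a function $h_\xi\ne0$ with $h_\xi I^1(\xi)\subset M$,
and to take $h=\prod h_{\xi_i}$.

Choose $s\in I^2(\theta)\setminus I^1(\theta)$ and
$s'\in I^2(\delta)\setminus I^1(\delta)$. As $\theta$ and $\delta$ are
fibered and nonparallel, there are $f\in I^1(\theta)$ and
$g\in I^1(\delta)$ with $\delta f\ne0$ and $\theta g\ne0$. Define an
$A$-linear map $\alpha:\cx\to A$ by
$$
\alpha(\eta)=(\theta s)(\delta s')(\delta f)\,\eta g,
$$
and put $\tau=\alpha(\theta)\ne0$. Let $\eta\in\cl$,
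$b\in I^1(\theta)$ and $b'\in I^1(\delta)$. Lemma \ref{identity},
applied to $\delta$ with the functions $g$ and $b's'$, gives
$b'(\delta s')(\eta g)\delta\in\cl$. Insert this field in place of
$\eta$ in the same lemma for $\theta$, with the functions $f$ and
$bs$. The result is
\begin{equation}\label{e1}
bb'\alpha(\eta)\in V .
\end{equation}
Taking $\eta=u\theta$ with $u\in V$, we obtain
\begin{equation}\label{e2}
\tau I^1(\theta)\subset M,\qquad \tau I^1(\delta)\subset M .
\end{equation}

Next let $m\in M$, $u\in V$ and $\eta\in\cl$. Since $\alpha$ is
$A$-linear,
$$
\tau(\eta m)u=\alpha([\eta,mu\theta])-m\,\alpha([\eta,u\theta]).
$$
Both brackets lie in $\cl$, so both terms on the right lie in $V$, by
(\ref{e1}) and the definition of $M$. Thus
\begin{equation}\label{e3}
\tau\,\eta m\in M\qquad\text{for all }\eta\in\cl,\ m\in M .
\end{equation}

The field $\xi$ cannot be parallel to both $\theta$ and $\delta$, so
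$\xi b\neq0$ for some $b\in I^1(\theta)\cup I^1(\delta)$. Then $\xi$
does not annihilate both $\tau$ and $\tau b$. By (\ref{e2}) there is
therefore an $m\in M$ with $\xi m\ne0$. Now (\ref{e3}) with
$\eta=c\xi$, $c\in I^1(\xi)$, shows that $h_\xi=\tau\,\xi m$ has the
required property. \qed

\subsection*{An invariant foliation}

\begin{thm}\label{foliation}
In either setting, suppose that
\begin{enumerate}
\item $\Gamma$ acts transitively on $X$,
\item $X$ carries two nonparallel fields of unipotent type, and
\item $A_{\rm int}$ is dense in $A$.
\end{enumerate}
Then the tangent bundle $T_X$ has a nonzero, involutive,
$\Gamma$-invariant subbundle $\cd$ with the following properties.
\begin{enumerate}
\item[a)] Every section of $\cd$ lies in $\cl$.
\item[b)] Let $u\in A$, and suppose $\eta$ and $u\eta$ lie in $\cl$.
Then either $\eta$ is a section of $\cd$, or every section of $\cd$
annihilates $u$.
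\item[c)] Every fibered field is a section of $\cd$.
\end{enumerate}
In particular, $\cl=\cx$ if the fibered fields span some tangent
space.
\end{thm}

\pf Let $\theta$ be one of the two fields in hypothesis 2.

\medskip

\noi {\it Step 1: $\cl$ contains a nonzero $A$-submodule.} In the
algebraic setting $A$ is finitely generated, so we may take $B=A$ in
Proposition \ref{multiplier}.

In the holomorphic setting $A$ is separable and metrizable. Hence
there are nonzero complete fields $\xi_1,\xi_2,\dots$ such that the
algebras $A_k$ generated by $I^1(\xi_1),\dots,I^1(\xi_k)$ have dense
union. Proposition \ref{multiplier} gives $h_k\ne0$ with
$h_kA_k\theta\subset\cl$. The set $P$ where none of the $h_k$ vanishes
is a dense $G_\delta$ in $X$.

The values of the fields $\vp_*\theta$, $\vp\in\Gamma$, span a
$\Gamma$-invariant family of subspaces $\ce_x\subset T_{X,x}$. By
transitivity these have constant dimension, and so form a nonzero
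holomorphic subbundle $\ce$. Let $\ce'_x$ be the span of the vectors
$(\vp_*\theta)(x)$ for which $x\in\vp(P)$. This family is also
$\Gamma$-invariant. Choose $\vp_1,\dots,\vp_r$ such that the
$\vp_{i*}\theta$ span $\ce$ on a nonempty open set. By Baire's Theorem
this set meets $\bigcap\vp_i(P)$. Thus $\ce'_x=\ce_x$ at one point,
and hence at every point.

Fix a compact set $Z\subset X$. Let $N_Z$ consist of the sections
$\zeta$ of $\ce$ such that, for every $u\in A$, the field $u\zeta$ is
a uniform limit on $Z$ of elements of $\cl$. This is an $A$-module.
Given $\vp\in\Gamma$, let $k$ be provided by Lemma \ref{approx}b) for
the compact set $\vp^{-1}(Z)$. Since $\vp_*(h_kA_k\theta)\subset\cl$,
we have $\vp_*(h_k\theta)\in N_Z$. At each point of $\vp(P)$ this
field is a nonzero scalar multiple of $\vp_*\theta$. So the values of
$N_Z$ span $\ce'_x=\ce_x$ at every $x\in X$. By Lemma \ref{approx}a),
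every section of $\ce$ is a uniform limit on $Z$ of elements of $\cl$.
As $Z$ is arbitrary and $\cl$ is closed, $\cl$ contains all sections
of $\ce$.

\medskip

\noi {\it Step 2: the subbundle $\cd$.} Let
$N=\{\zeta\in\cx\ ;\ A\zeta\subset\cl\}$. This is a nonzero
$\Gamma$-invariant submodule, closed in the holomorphic setting. By
transitivity its values form a subbundle $\cd$, and by Lemma
\ref{approx}a) $N$ is the module of all sections of $\cd$. This gives
a). For $\eta\in\cl$, $\zeta\in N$ and $u\in A$ we have
$$
u[\eta,\zeta]=[\eta,u\zeta]-(\eta u)\zeta\in\cl .
$$
Hence $[\cl,N]\subset N$, and in particular $\cd$ is involutive.

In the situation of b), it follows that for all $\zeta\in N$
$$
(\zeta u)\eta=[\zeta,u\eta]-u[\zeta,\eta]\in N .
$$
So $\zeta u$ vanishes on the open set where $\eta(x)\notin\cd_x$. If
this set is nonempty, then $\zeta u=0$ identically. This proves b).

Suppose a fibered field $\xi$ is not a section of $\cd$. By b) and
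Proposition \ref{shear}, a nonzero $\zeta\in N$ annihilates
$I^1(\xi)$, and so is parallel to $\xi$. Then $\xi(x)\in\cd_x$ on the
dense set where $\zeta(x)\ne0$, and hence everywhere. This
contradiction proves c). \qed

\begin{lem}\label{primitive}
A doubly transitive group of holomorphic diffeomorphisms preserves no
foliation of rank $r$ with $0<r<n$.
\end{lem}

\pf A leaf has more than one point and has measure zero. So there are
two distinct points on the same leaf and two points on different
leaves. No map preserving the foliation carries the first pair to the
second. \qed

\begin{cor}\label{criterion}
Let $X$ be a Stein manifold of dimension $n\ge2$ carrying a field of
unipotent type. Then $X$ has the density property if and only if
$\diff(X)$ is doubly transitive and $A_{\rm int}$ is dense in
$\co(X)$.
\end{cor}

\pf Assume the two conditions. If the $\Gamma$-translates of the given
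field were all parallel, they would define an invariant foliation of
rank one, contrary to Lemma \ref{primitive}. So Theorem
\ref{foliation} applies, and $\cd=T_X$ by the same lemma.

Conversely, assume the density property. Varolin \cite{v2} showed that
on a Stein manifold of dimension at least two it makes $\diff(X)$
$k$-transitive for all $k$. The closure of $A_{\rm int}$ is
$\Gamma$-invariant, hence stable under complete fields, hence stable
under $\cl=\cx$. It contains a nonconstant function $f$, and therefore
the ideal spanned by the functions $\eta(f\circ\vp)$ with $\eta\in\cx$
and $\vp\in\Gamma$. This ideal has no zeros, so it is dense by Lemma
\ref{approx}a). \qed

\section{Examples}\label{examples}

\subsection*{Flexible varieties}

Here we are in the algebraic setting. If $X$ is flexible and $n\ge2$,
then $\Gamma$ is $k$-transitive for every $k$
\cite[Theorem 0.1]{afkkz}.

\begin{prop}\label{integral}
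Let $X$ be a smooth flexible affine variety of dimension $n\ge2$. If
$A$ is integral over $A_{\rm int}$, then $X$ has the algebraic density
property.
\end{prop}

\pf The algebra $A$ is a finite $A_{\rm int}$-module, so $A_{\rm int}$
is finitely generated by the Artin--Tate Lemma. It is
$\Gamma$-invariant and contains a nonconstant function, so by double
transitivity it separates points. Thus the finite dominant morphism
$X\to{\rm Spec}\,A_{\rm int}$ is injective, and hence birational. The
conductor $\{u\in A\ ;\ uA\subset A_{\rm int}\}$ is then a nonzero
$\Gamma$-invariant ideal of $A$. It has no zeros, and so
$A_{\rm int}=A$. By Lemma \ref{lnd}, nonzero locally nilpotent fields
are of unipotent type. They span the tangent spaces, and Theorem
\ref{foliation} gives $\cl=\cx$. \qed

\medskip

\noi {\it Proof of Theorem \ref{flex}a)}: If the group is not a torus,
then $SL_2(\C)$ acts nontrivially, and $A_{\rm int}=A$ by Lemma
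\ref{sl2}. If it is a torus, then $A$ is spanned by weight vectors. As
the rank is at least two, each weight vanishes on a nonzero element of
the Lie algebra, and this element is a nonzero complete field. Again
$A_{\rm int}=A$, and Proposition \ref{integral} applies. \qed

\medskip

The next result is due to Kaliman and Kutzschebauch \cite{kk2} when
$Y$ is an affine space.

\begin{cor}
Let $Y$ be a smooth flexible affine variety, and $f\in\C[Y]$ a
nonconstant function with $df\ne0$ at each of its zeros. Then
$X=\{uv=f\}\subset\C^2\times Y$ has the algebraic density property.
\end{cor}

\pf The variety $X$ is smooth, and it is flexible by the suspension
theorem of \cite{akz}. The complete field $u\di_u-v\di_v$ annihilates
$\C[Y]$. If $\delta\ne0$ is locally nilpotent on $Y$, then
$u\delta+(\delta f)\di_v$ and $v\delta+(\delta f)\di_u$ are locally
nilpotent on $X$, and annihilate $u$ and $v$ respectively. So
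$A_{\rm int}=A$. \qed

\subsection*{Gizatullin surfaces}

\begin{lem}\label{finite}
Let $\theta$ and $\delta$ be nonparallel locally nilpotent fields on a
smooth affine surface $X$, and let $x\in I^1(\theta)$ and
$y\in I^1(\delta)$ be nonconstant. Then $(x,y):X\to\C^2$ is finite.
\end{lem}

\pf We first show that $y$ is proper on all but finitely many fibers
of $x$. Since $y$ is nonconstant, $\theta y\ne0$. Let $d\ge1$ be
maximal with $b=\theta^dy\ne0$. Both $b$ and $x$ are annihilated by
$\theta$, so they satisfy an irreducible polynomial relation
$p(x,b)=0$, and $p(\cdot,0)\not\equiv0$ because $b\neq0$. If
$p(c,0)\ne0$, then $b$ has no zeros on the curve $x^{-1}(c)$, and so
neither has $\theta$. This curve is therefore a finite union of orbits
of $\theta$. On each of them $y$ is a polynomial of degree $d$ in the
time parameter, which proves the claim.

Choose a smooth projective completion $\overline X$ on which $x$ and
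$y$ extend to morphisms to $\mathbb P^1$. Since $X$ is an affine
surface, $D=\overline X\setminus X$ is a connected curve. The fibers
$D_x=x^{-1}(\infty)$ and $D_y=y^{-1}(\infty)$ are nonempty unions of
components of $D$.

Let $C$ be a component of $D$ that meets $D_x$ but does not lie in it.
Then $x$ is nonconstant on $C$. For a general point $q\in C$, the
fiber of $x$ through $q$ contains no component of $D$, so $q$ is in
the closure of the part of that fiber lying in $X$. By the claim,
$y(q)=\infty$. Thus $C\subset D_y$. By symmetry, every component of
$D$ that meets $D_x\cup D_y$ lies in $D_x\cup D_y$. Connectedness
gives $D=D_x\cup D_y$. So $(x,y)$ is proper on $X$, and hence finite.
\qed

\medskip

\noi {\it Proof of Theorem \ref{flex}b)}: Flexibility and Lemma
\ref{lnd} provide $\theta,\delta,x,y$ as in Lemma \ref{finite}. Then
$A$ is integral over $\C[x,y]\subset A_{\rm int}$, and Proposition
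\ref{integral} applies. \qed

\medskip

\noi {\it Proof of Corollary \ref{giz}}: A Gizatullin surface is a
normal affine surface that can be completed by a chain of smooth
rational curves. This excludes $(\C^*)^2$. The surface $\C\times\C^*$
has the algebraic density property \cite{kk1}. On any other Gizatullin
surface only the constants are annihilated by all locally nilpotent
fields \cite{du}, so two such fields are nonparallel. They span some
tangent space. If the automorphism group is transitive, the surface is
therefore smooth and flexible, and Theorem \ref{flex}b) applies. \qed

\medskip

\rmk For surfaces and for actions of $SL_2(\C)$, the only complete
fields used above are overshears of locally nilpotent fields. The
proofs are unchanged if $\cl$ is the Lie algebra generated by these
overshears, and $A_{\rm int}$ and Theorem \ref{foliation}c) refer only
to locally nilpotent fields. So in these two cases $X$ has the
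stronger {\it algebraic overshear density property} of \cite{ak}.

\subsection*{The Heisenberg quotient}

Let $G$ be $\C^3$ with the product
$(a,b,c)(x,y,z)=(a+x,b+y,c+z+ay)$, let $\Lambda$ be the subgroup
$\Z^3$, and put $X=\Lambda\backslash G$. This is a principal
$\C^*$-bundle over $(\C^*)^2$, so it is Stein. Its fundamental group
$\Lambda$ has no abelian subgroup of finite index. Hence $X$ is not
among the spaces of \cite{kk3} or of Theorem \ref{homog}b).

\begin{thm}
The manifold $\Lambda\backslash G$ has the density property.
\end{thm}

\pf The group $G$ acts transitively on the right, and the left
invariant fields $P=\di_x$, $Q=\di_y+x\di_z$ and $W=\di_z$ descend to
complete fields on $X$, with $[P,Q]=W$. Let $\tau,\sigma\in\C$ and
$m,j\in\Z$, with $m\,{\rm Im}\,\tau>0$. The theta series
$$
\vartheta_{m,j}=\sum_{k\in\Z+j/m}\exp\Big(2\pi i m\big(z+ky+
\tfrac{\tau}{2}(x+k)^2+\sigma(x+k)\big)\Big)
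$$
converges locally uniformly and is $\Lambda$-invariant. Each term is
annihilated by the complete field $\theta=P-\tau Q-\sigma W$. Also
$W\vartheta_{m,j}=2\pi im\vartheta_{m,j}$.

Given $\tau$ not real, choose $m=\pm2$ with $m\,{\rm Im}\,\tau>0$. The
functions $\vartheta_{m,0}$ and $\vartheta_{m,1}$ involve different
Fourier modes in $y$. So their ratio is nonconstant, and it is
annihilated by $W$, while the functions themselves are not. Their
differentials are thus independent somewhere. Moreover
$\theta Q\vartheta_{m,0}=W\vartheta_{m,0}=2\pi im\vartheta_{m,0}$, so
$Q\vartheta_{m,0}\in I^2(\theta)\setminus I^1(\theta)$. Hence $\theta$
is of unipotent type. As $\tau$ and $\sigma$ vary, these fields span
every tangent space.

It remains to see that $A_{\rm int}$ is dense. By Laurent expansion
along the fibers, the spaces $A^{(m)}=\{f\ ;\ Wf=2\pi imf\}$,
$m\in\Z$, span a dense subspace of $A$. Each is the space of sections
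of a line bundle on $(\C^*)^2$, and
$A^{(0)}=I^1(W)\subset A_{\rm int}$. Let $m\ne0$, and fix $\tau$ and a
point $(x,y,z)$. Then $e^{-2\pi im\sigma x}\vartheta_{m,0}$ is a
Fourier series in $\sigma$ with nonzero terms. So the functions
$\vartheta_{m,0}$, as $\sigma$ varies, have no common zero. By Lemma
\ref{approx}a) they generate a dense $A^{(0)}$-submodule of $A^{(m)}$.
Theorem \ref{foliation} now gives $\cl=\cx$. \qed

\section{Proofs of Theorems \ref{main} and \ref{homog}}\label{proofs}

\noi {\it Proof of Theorem \ref{main}}: The group $SL_2(\C)$ acts
nontrivially on $X$. By Lemma \ref{sl2}, $n\ge2$ and hypotheses 2 and
3 of Theorem \ref{foliation} hold. Statement 1 implies 2 by
\cite{v2}, and 2 implies 3 by Lemma \ref{primitive}. If 3 holds, then
Theorem \ref{foliation} applies and its subbundle $\cd$ must be $T_X$.
Hence $\cl=\cx$. \qed

\medskip

For Theorem \ref{homog} we first dispose of solvable groups, which
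produce only familiar manifolds. We claim no novelty for this fact,
and include a proof for completeness.

\begin{lem}\label{solvable}
Let $G$ be a connected solvable complex Lie group and $K$ a closed
complex subgroup with finitely many components. If $G/K$ is Stein, it
is biholomorphic to $\C^k\times(\C^*)^l$ for some $k$ and $l$.
\end{lem}

\pf Let $\fk=\Lie K$, and let $U_0$ be a maximal compact subgroup of
$K$. Let $\mathbf G$ and $\mathbf K$ be the Zariski closures of
$\Ad G$ and $\Ad K$ in $GL(\fg)$, with unipotent radicals
$\mathbf G_u\supset\mathbf K_u$. By the Levi decomposition \cite{mo},
$\mathbf K=\mathbf D\ltimes\mathbf K_u$ with $\Ad U_0\subset\mathbf D$.
The group $\mathbf D$ embeds in the torus $\mathbf G/\mathbf G_u$, so
it is diagonalizable. In the connected solvable group $\mathbf G$,
every diagonalizable subgroup lies in a maximal torus, and maximal
tori are conjugate under $[\mathbf G,\mathbf G]=\Ad[G,G]$
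\cite[10.6]{bo}. So we can choose a maximal torus
$\mathbf T\supset\mathbf D$ and a maximal compact subgroup $U$ of $G$
with $\Ad U\subset\mathbf T$. The group $U$ is a real torus. Let $\fu$
be its Lie algebra, and let $\ft=\fu+i\fu$, an abelian subalgebra of
$\fg$.

We claim that $U_0\subset U$. If $\gamma\in\mathbf T$ and $v\in\ft$,
then $\ad(\gamma v)=\gamma(\ad v)\gamma^{-1}=\ad v$. So $\gamma v-v$
is central, and therefore fixed by $\mathbf G$. Since $\gamma$ is
semisimple, $\gamma v=v$. Thus $U_0$ centralizes $U$, the group $U_0U$
is compact, and the claim follows by maximality.

Put $\ft_0=\ft\cap(\fk+[\fg,\fg])$. Let $v=w+w'\in\ft_0$, with
$w\in\fk$ and $w'\in[\fg,\fg]$. Projecting $\ad v=\ad w+\ad w'$ to
$\Lie\mathbf T$ along $\Lie\mathbf G_u$, we see that
$\ad v\in\Lie\mathbf D$. As $\mathbf K$ preserves $\fk$, it follows
that $[\ft_0,\fk]\subset\fk$. Choose complements
$\ft=\ft_1\oplus\ft_0$ and $\ft_0=\ft_2\oplus(\ft\cap\fk)$. Then
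$\fk_1=\ft_2\ltimes\fk$ is a subalgebra of $\fk+[\fg,\fg]$.

Let $R$ be the universal cover of $G$, and $K'\subset K_1\subset R$
the connected subgroups with Lie algebras $\fk\subset\fk_1$. Since
$K_1$ is simply connected, $K_1=\exp(\ft_2)\ltimes K'$. Refining the
chain of ideals
$$
\fk+[\fg,\fg]\ \subset\ \ft_1\oplus(\fk+[\fg,\fg])\ \subset\ \fg,
$$
we get an adapted basis containing bases of $\ft_1$ and of $\fk_1$.
Place these last, in this order. By Lemma \ref{coords} there is a
biholomorphism
$$
\C^m\times(\ft_1\oplus\ft_2)\to R/K',\qquad
(z,v)\mapsto\sigma(z)\exp(v)K'.
$$
The preimage of $U$ in $R$ is $\exp\fu$, and $K=U_0K^0$. So the
preimage of $K$ is generated by $K'$ and elements $\exp\lambda$ with
$\lambda\in\fu$. Right multiplication by such an element fixes $z$,
and translates $v$ by the component of $\lambda$ in
$\ft_1\oplus\ft_2$. Hence $G/K$ is the product of $\C^m$ with the
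quotient of a vector space by a discrete subgroup. This quotient is a
connected abelian Stein Lie group, and every such group is isomorphic
to some $\C^a\times(\C^*)^l$ \cite{mm}. \qed

\medskip

\noi {\it Proof of Theorem \ref{homog}}: Dividing by the kernel of the
action preserves the hypotheses, so we assume that $G$ acts
effectively. If $G$ is solvable we are in case b), and Lemma
\ref{solvable} gives $X\cong\C^k\times(\C^*)^l$ with $k\ge1$ and
$k+l\ge2$. These manifolds have the density property \cite{v1}.

Otherwise $\fg$ has a Levi subalgebra $\fs\ne0$. By Lemma \ref{sl2},
Theorem \ref{foliation} applies, and we must show that $\cd=T_X$. The
root vectors of $\fs$ are fibered by Lemma \ref{sl2}, so they are
sections of $\cd$. Since $\cd$ is involutive and $G$-invariant, the
same holds for all elements of the ideal $\fq$ spanned by $\Ad(G)\fs$.
The quotient $\fg/\fq$ is solvable. In case a) it is also perfect, so
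$\fq=\fg$ and we are done.

In case b), let $U$ be a maximal compact subgroup of $G$ containing a
maximal compact subgroup $U_0$ of $K$. After conjugating $\fs$, we may
assume that $\fu=\Lie U$ contains a compact real form of $\fs$. We
claim that the elements of $\fu$ are sections of $\cd$. Write
$\fu=[\fu,\fu]\oplus\fz$ with $\fz$ central. The first summand is
perfect, so it lies in $\fq$. The second is spanned by elements $Y$
with $\exp(2\pi Y)=1$. Such a $Y$ commutes with $\fs$. Let $E,F,H$ be
a standard triple in $\fs$. Then $Y$ and $iH$ generate an action of a
compact torus, so their joint eigenfunctions span a dense subspace of
$A$. As $H\ne0$, there is an $f\ne0$ with $Yf=\mu f$, $Hf=\nu f$ and
$\nu\ne0$. The complete field $\eta=Y-(\mu/\nu)H$ annihilates $f$, so
$\eta$ and $f\eta$ lie in $\cl$. The section $H$ of $\cd$ does not
annihilate $f$. By Theorem \ref{foliation}b), $\eta$ is a section of
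$\cd$, and hence so is $Y$. This proves the claim.

Let $x_0$ be the base point of $G/K$, and put
$$
\fj=\{Y\in\fg\ ;\ Y(x_0)\in\cd_{x_0}\}.
$$
The preimage of $\cd$ under $G\to X$ is the left invariant
distribution defined by $\fj$. It is involutive, so $\fj$ is a
subalgebra. It contains $\fk$, $\fq$ and $\fu$. The corresponding
connected subgroup $J$ therefore contains $U$ and $K=U_0K^0$, and the
leaves of $\cd$ are the translates of $Jx_0$.

Let $\tilde Q\subset\tilde J$ be the connected subgroups with Lie
algebras $\fq\subset\fj$ in the universal cover $\tilde G$. Apply
Lemma \ref{coords} to the subgroup $\tilde J/\tilde Q$ of the simply
connected solvable group $\tilde G/\tilde Q$, and lift the one
parameter groups to $\tilde G$. This gives a biholomorphism
$\C^m\times\tilde J\to\tilde G$, $(z,j)\mapsto\sigma(z)j$, where $m$
is the corank of $\cd$. The preimage of $U$ in $\tilde G$ is
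connected, so it lies in $\tilde J$. In particular $\tilde J$ contains
the kernel of $\tilde G\to G$. Consequently
$$
X\cong\C^m\times J/K,
$$
and $\cd$ is the tangent bundle along the second factor. That factor
is a closed submanifold of $X$, so it is Stein. If $m>0$, then
$\di/\di z_1$ is a fibered field that is not a section of $\cd$,
contrary to Theorem \ref{foliation}c). Hence $m=0$ and $\cd=T_X$. \qed

\section{Lifting arguments: proof of Theorem \ref{lift}}\label{lifting}

Let $\pi:\tilde X\to X$ be a connected covering. The manifold
$\tilde X$ is Stein \cite{st}. A nontrivial action of the simply
connected group $SL_2(\C)$ on $X$ lifts to $\tilde X$. By Lemma
\ref{sl2}, hypotheses 2 and 3 of Theorem \ref{foliation} hold on
$\tilde X$.

Lifting vector fields is a continuous homomorphism of Lie algebras
that preserves completeness. Since $X$ has the density property, the
lift of every holomorphic field on $X$ lies in the algebra $\cl$ of
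$\tilde X$. This observation is from \cite{tv}.

The closed linear span of the complete fields on $X$ is invariant
under their flows. It is thus a Lie algebra, and so it contains all
holomorphic fields. Hence complete fields span every tangent space of
$X$, and their lifts do the same on $\tilde X$. The orbits of
$\diff(\tilde X)$ are therefore open, and this group is transitive.

Theorem \ref{foliation} now provides a subbundle $\cd\ne0$ of
$T_{\tilde X}$. Choose $u\in\co(X)$ such that some section of $\cd$
does not annihilate $u\circ\pi$. If $\eta$ is the lift of any
holomorphic field on $X$, then $\eta$ and $(u\circ\pi)\eta$ both lie
in $\cl$. By Theorem \ref{foliation}b), $\eta$ is a section of $\cd$.
Such lifts span every tangent space, so $\cd=T_{\tilde X}$, and
$\tilde X$ has the density property. \qed

\end{document}
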